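\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Res}{\mathop{\mathrm{Res}}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\Up}{\Upsilon}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Givental formula for admissible spectral curves]
{A Givental formula for the topological recursion with arbitrary admissible ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

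\begin{document}

\begin{abstract}
We extend the identification of the Givental formula with the topological recursion from simple ramification points to all the local types $(r,s)$, $r\equiv\pm1 \pmod s$, admitted by the Bouchard--Eynard recursion. To this end we construct, for each type, a tautological cohomological field theory of pure degree whose descendant integrals are the correlators of the curve $x=z^r/r$, $y=z^{s-r}$. Such classes were known only for $s=r\pm1$. As an application we show that the recursion on any compact admissible spectral curve computes a cohomological field theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Givental theory}
A cohomological field theory (CohFT) is a system of classes on the moduli spaces $\Mb_{g,n}$ that is compatible with the gluing of curves. Two operations produce new CohFTs from old ones: the translation by a vector series $T$, and the action of a symplectic matrix series $R$ \cite{Giv,PPZ}. Teleman \cite{Tel} showed that, starting from sums of rescaled copies of the trivial theory, they yield the semisimple CohFTs. The operations themselves do not require semisimplicity, so any other supply of basic theories gives a larger class of Givental formulas.

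\subsection{Topological recursion theory}
The topological recursion \cite{EO} assigns differentials $\om_{g,n}$ to a curve with two functions $x,y$ and a two-point function $B$. Dunin-Barkowski, Orantin, Shadrin and Spitz \cite[Theorem 4.1]{DOSS} identified it with the Givental formula when the zeros of $dx$ are simple and $dy$ is regular and nonzero there; see also \cite{Eyn}.

The recursion was extended to higher ramification in \cite{BHLMR,BE}. A ramification point has type $(r,s)$ if $x\sim z^r$ and $y\sim z^{s-r}$ near it. For coprime $r$ and $s$ with $1\le s\le r+1$, the output is symmetric precisely when $r\equiv\pm1\pmod s$ \cite{BBCCN}. These types are called admissible. The correlators of any admissible curve are sums over graphs whose vertices carry the correlators of the model curves $x=z^r/r$, $y=z^{s-r}$ \cite{BBCCN,BKS}. This is a statement about numbers, and it provides no classes on $\Mb_{g,n}$.

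Classes are known for two series of types. For $s=r+1$ one gets Witten's $r$-spin class \cite{DNOPS,CCGG,BKS}. For $s=r-1$ one gets the class $\Theta^r$ of Chidambaram, Garcia-Failde and Giacchetto \cite{CGG}; the case $r=2$ goes back to \cite{ChN,Nor}. Whether every admissible curve has such an interpretation is asked in \cite[Section 1.2]{BBCKS}, following \cite{BBCCN} and \cite[Conjecture 7.23]{BKS}. The natural candidates were the top degrees $\Theta^{r,s}$ of the Chiodo classes. Bouchard, Chidambaram, Giacchetto and Shadrin \cite{BCGS} proved that these are computed by a different recursion, which disagrees with that of Bouchard and Eynard for $s<r-1$, and they record the original question as open.

\subsection{Goals of the paper}
We answer this question for all admissible types. We construct a CohFT $\Up^{r,s}$ of rank $r-1$, given by an explicit tautological formula, whose descendant integrals are the correlators of the model curve (Theorem~\ref{thm:classes}). The new cases are all the admissible pairs with $s\le r-2$. We then prove that the theories
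\[
R.\,T\Big(\bigoplus_{i=1}^N h_i^{2-2g-n}\,\Up^{r_i,s_i}_{g,n}\Big)
\]
are computed by the recursion on explicit local spectral curves, and that, conversely, the correlators of any admissible local curve are integrals of explicit tautological classes (Theorem~\ref{thm:main}). The theorem of \cite{DOSS} is the case where all types are $(2,3)$. For a compact curve the classes always form a CohFT (Corollary~\ref{cor:compact}).

The class $\Up^{r,s}$ is a limit of semisimple theories. We deform the model curve over an affine space in such a way that the generic member is covered by \cite{DOSS} and only two things can happen in codimension one. Either critical points of $x$ collide at a point where $dy$ is regular and nonzero, or a simple pole of $y$ meets a simple critical point. The relations of Pixton and of Kazarian--Norbury show that the classes stay finite in both situations. Hence they are polynomial in the parameters, and can be evaluated at the origin.

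That limits might answer the question was suggested in \cite{BBCKS}, where limits of correlators are studied. For $2\le s\le r-2$ the generic member of the deformation used there still has irregular ramification points, so we use another one. Cancellation of poles in the Givental formula is the method of \cite{PPZ,CGG}. The reduction to a generic point of the discriminant was used for Frobenius manifolds by Milanov \cite{Mil} and Janda \cite{Jan}.

\subsection{Organization of the paper}
Sections~\ref{sec:giv} and~\ref{sec:tr} fix conventions and state the known results that we use on the two sides. Section~\ref{sec:deg} treats the two basic degenerations. Section~\ref{sec:classes} constructs the classes $\Up^{r,s}$. Section~\ref{sec:id} contains the identification and its application to compact curves.

\section{Givental group action and stable graphs}\label{sec:giv}

In this section we recall the Givental action on cohomology classes, following \cite[Section 2]{PPZ}. We only consider $\Mb_{g,n}$ with $n\ge1$, and degrees of classes are complex degrees. The map $\pi$ forgets the last marked point, and $\pi_m$ forgets the last $m$ points.

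\subsection{Sums over graphs}
Let $V$ be a finite-dimensional vector space with a nondegenerate symmetric form $\eta$. A CohFT is a system of $S_n$-equivariant maps $\Lambda_{g,n}\colon V^{\otimes n}\to H^*(\Mb_{g,n})$ whose pull-backs by the gluing maps are obtained by inserting the bivector $\eta^{-1}$ at the node. No unit is required. We allow arguments in $V[[\zeta]]$, with $\zeta$ acting as $\psi_j$ in the $j$-th argument.

For a symmetric $E(\zeta,\zeta')\in V\otimes V[[\zeta,\zeta']]$ put
\begin{equation}
(E\star\Lambda)_{g,n}(v_1,\dots,v_n)=\sum_\Gamma\frac1{|\Aut\,\Gamma|}\,
\mathrm{gl}_{\Gamma*}\Big[\Big(\bigotimes_{\text{vertices}}\Lambda\Big)
\Big(\bigotimes_{\text{leaves}}v_j\otimes\bigotimes_{\text{edges}}E\Big)\Big],
\end{equation}
where $\Gamma$ runs over the stable graphs of genus $g$ with $n$ leaves. Colouring the edges in two colours and contracting those of the first colour gives
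\begin{equation}\label{eq:add}
(E+E')\star\Lambda=E'\star(E\star\Lambda).
\end{equation}

\subsection{The two actions}
A series $R(\zeta)\in\mathrm{Id}+\zeta\,\mathrm{End}(V)[[\zeta]]$ is symplectic if
\begin{equation}
E_R=\frac{\eta^{-1}-\big(R^{-1}(\zeta)\otimes R^{-1}(\zeta')\big)\eta^{-1}}{\zeta+\zeta'}
\end{equation}
is a power series. In this case
\[
(R.\Lambda)_{g,n}(v_1,\dots,v_n)=(E_R\star\Lambda)_{g,n}(R^{-1}v_1,\dots,R^{-1}v_n)
\]
is a CohFT whenever $\Lambda$ is. The translation by $T\in V[[\zeta]]$ is defined for $v_j\in V$ by
\begin{equation}\label{eq:transl}
(T\Lambda)_{g,n}(v_1,\dots,v_n)=\sum_{m\ge0}\frac1{m!}\,\pi_{m*}\Lambda_{g,n+m}(v_1,\dots,v_n,T,\dots,T),
\end{equation}
provided that the sum is finite.

\section{Topological recursion}\label{sec:tr}

In this section we recall the recursion and its expansions in graphs, and we attach cohomology classes to curves with simple ramification.

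\subsection{Admissible local curves}

\begin{definition}
A pair $(r,s)$ is \emph{admissible} if $r\ge2$, $1\le s\le r+1$ and $r\equiv\pm1\pmod s$. An \emph{admissible local curve} consists of $N$ formal discs with
\[
x^i=\frac{z^{r_i}}{r_i},\qquad y^i=h_i\,z^{s_i-r_i}\big(1+O(z)\big),\qquad
B^{ij}=\delta_{ij}\frac{dz\,dz'}{(z-z')^2}+B^{ij}_\reg,
\]
where the pairs $(r_i,s_i)$ are admissible, $h_i\ne0$, and $B_\reg$ is regular and symmetric. Additive constants in $x^i$ and $y^i$ are ignored. The curve is \emph{simple} if all types are $(2,3)$. The \emph{model curve} of type $(r,s)$ has $N=1$, $y=z^{s-r}$ and $B_\reg=0$.
\end{definition}

We put $\om_{0,1}=-y\,dx$ and $\om_{0,2}=B$. The sign, which is that of \cite{BCGS}, and the normalization of $z$ differ from \cite{DOSS}. For a set $Z$ of $k$ points and $w=(w_1,\dots,w_n)$ let
\[
\mathcal E^{(k)}_{g,n}(Z;w)=\sum\prod_c\om_{g_c,|Z_c|+|I_c|}(Z_c,w_{I_c}).
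\]
The sum is over the partitions of $Z$ into nonempty blocks $Z_c$, the distributions $\{1,\dots,n\}=\bigsqcup_c I_c$, and the genera $g_c\ge0$ with $\sum_c(g_c-1)=g-k$. Factors $\om_{0,1}$ are included. We use the Bouchard--Eynard recursion through the following characterization.

\begin{theorem}[\cite{BBCCN,BKS}, {\cite[Section 2]{BBCKS}}]\label{thm:loop}
The correlators $\om_{g,n}$, $2g-2+n>0$, of an admissible local curve are the unique symmetric differentials that satisfy the projection property
\begin{equation}\label{eq:proj}
\om_{g,n+1}(z_0,w)=\sum_{\mathrm{discs}}\Res_{z\to0}\Big(\int_0^zB(\cdot,z_0)\Big)\om_{g,n+1}(z,w)
\end{equation}
and, on each disc of type $(r,s)$ and for $1\le k\le r$, the loop equations
\begin{equation}\label{eq:loop}
\sum_{Z\subset\{z'\,:\,z'^r=z^r\},\ |Z|=k}\mathcal E^{(k)}_{g,n}(Z;w)
=O\big(z^{r(\lfloor s(k-1)/r\rfloor+1)}\big)\Big(\frac{dz}z\Big)^k.
\end{equation}
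In both formulas $2g-1+n>0$.
\end{theorem}

\subsection{Laplace transform}
Let $V_r=\la{e_1,\dots,e_{r-1}}$ with $\eta(e_a,e_b)=\delta_{a+b,r}$. On a disc with $x=z^r/r$, the formal Laplace transform $\alpha\mapsto\la\alpha\in V_r((\zeta))$ of Laurent one-forms is defined termwise by
\begin{equation}\label{eq:laplace}
\la{z^{a-1}dz}=e_a\quad(1\le a<r),\qquad \la{z^{rk-1}dz}=0\quad(k\in\mathbb Z),\qquad
\la{\varphi\,dx}=\zeta\la{d\varphi}.
\end{equation}
Thus $\la{d(z^{rk+a})}=(rk+a)!^{(r)}\zeta^ke_a$ for $k\ge0$, where $(rk+a)!^{(r)}=a(a+r)\cdots(a+rk)$. For $r=2$ this is the formal Gaussian integral.

On a local curve the transform takes values in $V((\zeta))$, where $V=\bigoplus_iV_{r_i}$. We write $e_\mu$, $\mu=(i,a)$, for the basis of $V$, and $e^\mu$ for the $\eta$-dual basis. Bidifferentials are transformed in both variables. We set
\begin{equation}\label{eq:dict}
\tau^i=h_iz^{s_i-1}dz-y^idx^i,\qquad T=\la\tau,\qquad E=\la{B_\reg},
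\end{equation}
and, with the residue taken on the $i$-th disc,
\[
d\xi^{(i,a)}_k(w)=(r_ik+a)!^{(r_i)}\Res_{z\to0}\frac{dz}{z^{r_ik+a+1}}\int_0^zB(\cdot,w).
\]
For regular forms $\alpha_j$, let $\om_{g,n}[\alpha_1,\dots,\alpha_n]$ be the total residue in all variables of $\om_{g,n}\prod_j\int_0^{z_j}\alpha_j$. By \eqref{eq:proj}, a system of classes $\Lambda$ satisfies $\om_{g,n}[\alpha_1,\dots,\alpha_n]=\int\Lambda_{g,n}(\la{\alpha_1},\dots,\la{\alpha_n})$ for all $\alpha_j$ if and only if
\begin{equation}\label{eq:expansion}
\om_{g,n}=\sum_{\mu_j,k_j}\int_{\Mb_{g,n}}\Lambda_{g,n}(e_{\mu_1},\dots,e_{\mu_n})\prod_{j=1}^n\psi_j^{k_j}\,d\xi^{\mu_j}_{k_j}(z_j).
\end{equation}

\subsection{Expansions in graphs}
Denote by $\om^{r,s}_{g,n}$ the correlators of the model curve.

\begin{theorem}[{\cite[Section 5]{BBCCN}, \cite[Section 7]{BKS}}]\label{thm:decomp}
For an admissible local curve, $\om_{g,n}[\alpha_1,\dots,\alpha_n]$ is the sum, with weights $1/|\Aut|$, over the stable graphs of genus $g$ with $n$ ordinary leaves, any number of unlabelled dilaton leaves, and an index $i$ at each vertex. A vertex of genus $g'$ and total valence $n'$ carries the multilinear form $h_i^{2-2g'-n'}\om^{r_i,s_i}_{g',n'}[\,\cdot\,]$. These forms are evaluated on $\alpha_j$ at the ordinary leaves, on $\tau$ at the dilaton leaves, and on $B_\reg$ at the edges.
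\end{theorem}

For a simple curve, $V=\C^N$ has the orthonormal basis $e_{(i,1)}$. Write the $i$-th component of $\la{dy}$ as $h_i\exp(-\sum_{k\ge1}c^i_k\zeta^k)$. Let $\Lambda^y$ be the direct sum of the rank one CohFTs $h_i^{2-2g-n}\exp(\sum_kc^i_k\kappa_k)$. We define the \emph{classes of the curve} by
\begin{equation}\label{eq:Omega}
\Omega_{g,n}(\alpha_1,\dots,\alpha_n)=(E\star\Lambda^y)_{g,n}(\la{\alpha_1},\dots,\la{\alpha_n}).
\end{equation}
They are tautological. They do not depend on the signs of the local coordinates, since a change of sign multiplies a vertex together with its half-edges by $(-1)^{2-2g'-n'}(-1)^{n'}=1$. We often abbreviate $(\alpha_1,\dots,\alpha_n)$ to $\alpha$. With the dilaton leaves pushed forward to $\kappa$-classes, the graph formula for simple curves reads as follows.

\begin{theorem}[\cite{Eyn}, {\cite[Section 3]{DOSS}}]\label{thm:DOSS}
For a simple curve, $\om_{g,n}[\alpha]=\int_{\Mb_{g,n}}\Omega_{g,n}(\alpha)$.
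\end{theorem}

\begin{lemma}\label{lem:props}
The classes of a simple curve have the following properties.
\begin{enumerate}
\item Inserting $\varphi\,dx$ at the $j$-th point is the same as inserting $d\varphi$ and multiplying by $\psi_j$. Forms $f(x)dx$ give zero. Adding a function of $x$ to $y$ does not change $\Omega_{g,n}$, and replacing $y$ by $cy$ multiplies it by $c^{2-2g-n}$.
\item $\Omega_{g,n+1}(\alpha,y\,dx)=\psi_{n+1}\pi^*\Omega_{g,n}(\alpha)$.
\item If $y$ is replaced by $y+\lambda f$ with $f$ regular, then $\partial_\lambda\Omega_{g,n}(\alpha)=-\pi_*\Omega_{g,n+1}(\alpha,f\,dx)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:laplace} and \eqref{eq:Omega}. In $\Omega_{g,n+1}(\alpha,f\,dx)$ the last leaf carries $\psi_{n+1}\la{df}(\psi_{n+1})$. The factor $\psi_{n+1}$ kills the graphs that become unstable when this leaf is removed. It also allows us to replace the other $\psi$-classes at its vertex by their pull-backs. Since $\kappa_k=\pi^*\kappa_k+\psi_{n+1}^k$, the class at this vertex is $\pi^*\Lambda^y/\la{dy}(\psi_{n+1})$. So we get the sum over the graphs for $\Omega_{g,n}(\alpha)$ with one chosen vertex, whose class is pulled back and multiplied by $\psi_{n+1}\cdot(\la{df}/\la{dy})(\psi_{n+1})$.

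For $f=y$ this gives (2). In general, the push-forward multiplies the chosen vertex by $\sum_{k\ge0}\kappa_k[\zeta^k](\la{df}/\la{dy})$. This gives (3), because $\Lambda^y=\exp(-\sum_{k\ge0}\kappa_k[\zeta^k]\log\la{dy})$ on each summand.
\end{proof}

\section{Degenerations of simple curves}\label{sec:deg}

In this section we show that the classes \eqref{eq:Omega} stay finite in two kinds of limits.

\subsection{Regular degenerations}
A \emph{degeneration} is a finite union of discs with data $x_t,y_t,B_t$ that depend on a small parameter $t\in\C$. We require $x$ to be holomorphic and $y$ meromorphic in $(z,t)$, and $B$ to be holomorphic apart from its standard double pole. The function $x_0$ has one critical point in each disc. For $t\ne0$, the germs at the critical points of $x_t$ must form a simple curve. We shrink the discs and the range of $t$ freely.

\begin{definition}
A degeneration is \emph{regular} if all classes $\Omega_{g,n}(\alpha)$ extend holomorphically to $t=0$ whenever the forms $\alpha_j$ are holomorphic in $(z,t)$. Let $\beta$ be a meromorphic form on a regular degeneration, with no poles at the critical points for $t\ne0$. We call $\beta$ \emph{harmless} if all classes $\Omega_{g,n+1}(\alpha,\beta)$ with $n\ge1$ extend as well.
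\end{definition}

The class $\Omega_{g,n}$ vanishes on multiples of $x_t'(z)^M$ for $M>2(3g-3+n)$. By Weierstrass division it is therefore enough to test these conditions on the forms $z^jdz$. For the same reason, they continue to hold when a bidifferential that is holomorphic in $(z,z',t)$ is inserted in two of the arguments.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item Suppose that each disc, taken alone with some two-point function, is regular. Then the union is regular for any $B$, and a form that is harmless on each disc is harmless on the union.
\item Let $f$ be holomorphic in $(z,t)$, and let $y+\lambda f$ define a simple curve for all $|\lambda|<2$ and $0<|t|<\delta$. Then regularity and harmlessness pass from $y$ to $y+f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The difference $b$ between $B$ and the direct sum of the given two-point functions is holomorphic. By \eqref{eq:add}, $\Omega$ is a finite sum over graphs with the classes of the single discs at the vertices and $b$ on the edges. Each term is holomorphic at $t=0$. For the second claim, note that the vertex carrying $\beta$ has another half-edge, since $n\ge1$ and the graph is connected.

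(2) The classes of $y+\lambda f$ are holomorphic for $|\lambda|<2$ and $0<|t|<\delta$. By Lemma~\ref{lem:props}(3), their $m$-th derivatives at $\lambda=0$ are $(-1)^m\pi_{m*}\Omega_{g,n+m}(\alpha,f\,dx,\dots,f\,dx)$, and these are holomorphic at $t=0$. So each Laurent coefficient of negative order in $t$ is a holomorphic function of $\lambda$ with zero Taylor series, and it vanishes at $\lambda=1$. The same argument applies with $\beta$ inserted.
\end{proof}

We pass from one parameter to several by the following form of Hartogs' principle.

\begin{lemma}\label{lem:hartogs}
Let $F$ be a rational function on $\C^M$, regular on a dense Zariski open set $U$, and let $S\subset\C^M$ be a subvariety of codimension at least two. Suppose that, for every $t_0\notin S$, the restriction of $F$ to every line through $t_0$ that meets $U$ is bounded near $t_0$. Then $F$ is a polynomial.
\end{lemma}

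\begin{proof}
Otherwise write $F$ in lowest terms, and take for $t_0$ a zero of the denominator that lies neither in $S$ nor on the zero set of the numerator.
\end{proof}

We apply this to families in which $x$ is a polynomial, $y$ and the inserted forms are rational, and $B=dz\,dz'/(z-z')^2$. The coefficient of each decorated graph in \eqref{eq:Omega} is then a rational symmetric function of the critical points, and hence a rational function of the parameters.

\subsection{Collision of critical points}

\begin{proposition}\label{prop:A}
A degeneration is regular if $y$ is holomorphic in $(z,t)$ and $dy_0$ does not vanish at the critical points of $x_0$.
\end{proposition}

\begin{proof}
Let $(\mathrm P_k)$ be the following statement: the classes of the curve
\begin{equation}\label{eq:versal}
x=\frac{z^k}k+\sum_{j=0}^{k-2}a_jz^j,\qquad y=z,\qquad B=\frac{dz\,dz'}{(z-z')^2},
\end{equation}
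evaluated on polynomial forms, are polynomial in the $a_j$.

\emph{Step 1. $(\mathrm P_k)$ implies the proposition for a disc on which $x_0$ has ramification index $k$.}
By versality, there is a coordinate $z$, depending holomorphically on $t$, in which $x_t$ has the form \eqref{eq:versal} with $a_j(0)=0$ for $j\ge1$. Write $y=cz+f$ with $c=y_0'(0)\ne0$. The values of $f'$ at the critical points tend to zero with $t$. So Lemma~\ref{lem:local} and a rescaling of $y$ reduce the claim to the curve \eqref{eq:versal}.

\emph{Step 2. $(\mathrm P_2)$ and $(\mathrm P_3)$ hold.}
The first is trivial. For the second we recall Pixton's relations. Put
\[
\mathsf B_0(\zeta)=\sum_{m\ge0}\frac{(6m)!}{(2m)!(3m)!}(-\zeta)^m,\qquad
\mathsf B_1(\zeta)=\sum_{m\ge0}\frac{1+6m}{1-6m}\,\frac{(6m)!}{(2m)!(3m)!}(-\zeta)^m.
\]
For $b\in\{0,1\}^n$ consider the sum over stable graphs with a sign $\sigma=\pm1$ at each vertex, with the following weights. A vertex of genus $g'$ carries $(2\sigma)^{g'-1}\exp(-\sum_j\kappa_j[\zeta^j]\log\mathsf B_0(\sigma\zeta))$. The $j$-th leaf carries $\sigma^{b_j}\mathsf B_{b_j}(\sigma\psi_j)$. An edge carries
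\[
\frac{\sigma+\sigma'-\sigma\mathsf B_1(\sigma\psi)\mathsf B_0(\sigma'\psi')-\sigma'\mathsf B_0(\sigma\psi)\mathsf B_1(\sigma'\psi')}{\psi+\psi'}.
\]
The degree $D$ part $\mathcal R^D_{g,b}$ of this sum is $2^g$ times the class of \cite[Theorem 1]{PPZ}. That theorem states that it vanishes for $3D>g-1+|b|$.

Now let $x=z^3/3-\rho^2z$, with critical points $p=\pm\rho$. We have $x-x(p)=pv^2+v^3/3$ for $v=z-p$, and the expansion of the Gaussian integral gives
\[
\la{z^jdz}_p=(2p)^{-1/2}\,p^j\,\mathsf B_j\Big(\frac{-\zeta}{576\,p^3}\Big),\qquad j=0,1.
\]
By Lemma~\ref{lem:bezout} below, $(\zeta+\zeta')E_{pp'}=\delta_{pp'}-\la{(z+z')\,dz\,dz'}_{pp'}$. Move the factors $(2p)^{-1/2}$ from the half-edges to the vertices, and use $2p\,\delta_{pp'}=p+p'$. The degree $D$ part of $\Omega_{g,n}(z^{b_1}dz,\dots,z^{b_n}dz)$ becomes
\[
(-576)^{-D}\rho^{\,g-1+|b|-3D}\,\mathcal R^D_{g,b}.
\]
It is a rational function of $\rho^2$, and it vanishes if the exponent is negative. So it is a polynomial in $\rho^2$. Other polynomial forms reduce to these by $z^{j+2}dz=z^jdx+\rho^2z^jdz$ and Lemma~\ref{lem:props}(1).

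\emph{Step 3. $(\mathrm P_k)$ holds for all $k$.}
Outside a set of codimension two, all ramification indices of \eqref{eq:versal} in $\C$ are at most three. Steps 1 and 2 and Lemma~\ref{lem:local}(1) verify the hypothesis of Lemma~\ref{lem:hartogs}, which gives $(\mathrm P_k)$.

The proposition now follows from Step 1 and Lemma~\ref{lem:local}(1).
\end{proof}

The lemma used in Step 2 is an explicit form of Eynard's factorization \cite[Appendix B]{Eyn}.

\begin{lemma}\label{lem:bezout}
Let $x$ be a polynomial with simple critical points, and let $B=dz\,dw/(z-w)^2$. Then for any two critical points $p,p'$,
\[
\delta_{pp'}-(\zeta+\zeta')E_{pp'}(\zeta,\zeta')=\Big\langle\frac{x'(z)-x'(w)}{z-w}\,dz\,dw\Big\rangle_{pp'}.
\]
\end{lemma}

\begin{proof}
Write $x(z)=x(p)+u^2/2$ and $x(w)=x(p')+v^2/2$. The form $\frac{dw}{w-z}-\delta_{pp'}\frac{dv}{v-u}$ is regular near $(p,p')$, and its differential in $z$ is $B_\reg$. By \eqref{eq:laplace},
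\[
\zeta E_{pp'}=\Big\langle\frac{x'(z)\,dz\,dw}{w-z}-\delta_{pp'}\frac{u\,du\,dv}{v-u}\Big\rangle.
\]
Add the symmetric formula for $\zeta'E_{pp'}$ and use $\la{du\,dv}=1$.
\end{proof}

\subsection{Collision of a critical point with a pole}
Define numbers $c_k$ and classes $K_D$ of degree $D$ by
\[
\exp\Big(-\sum_{k\ge1}c_k\zeta^k\Big)=\sum_{k\ge0}(-1)^k(2k+1)!!\,\zeta^k,\qquad
\exp\Big(\sum_{k\ge1}c_k\kappa_k\Big)=\sum_{D\ge0}K_D.
\]
The following was conjectured in \cite{KN} and proved in \cite[Corollary C]{CGG}. On $\Mb_{g,n}$ with $n\ge1$ we have $K_D=0$ for $D>2g-2+n$, and $K_{2g-2+n}$ is Norbury's class $\Theta_{g,n}$. This class satisfies $\Theta_{g,n+1}=\psi_{n+1}\pi^*\Theta_{g,n}$ \cite{Nor}.

\begin{proposition}\label{prop:B}
Consider a degeneration with one disc, on which
\[
x=\frac{u^2}2+a(t),\qquad y=\frac{c(t)}{u-\eps(t)}+f.
\]
Assume that $a,c,\eps,f$ are holomorphic, $c(0)\ne0$, and $\eps(t)=0$ only for $t=0$. Then the degeneration is regular, and $\beta=du/(u-\eps)$ is harmless.
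\end{proposition}

\begin{proof}
The derivative of $c/(u-\eps)$ at $u=0$ tends to infinity as $t\to0$. By Lemma~\ref{lem:local} and a rescaling we may therefore assume that $f=0$, $c=1$ and $E=0$. Then $\Omega_{g,n}(\alpha)=\Lambda^y_{g,n}\prod_j\la{\alpha_j}(\psi_j)$, and $\la{dy}=-\eps^{-2}\sum_k(2k+1)!!\,(\zeta/\eps^2)^k$. Hence
\[
\Lambda^y_{g,n}=\sum_D(-\eps^2)^{2g-2+n-D}K_D=\Theta_{g,n}+O(\eps^2),
\]
which proves regularity. Next, $y\,dx=du+\eps\beta$. For stable $(g,n)$, Lemma~\ref{lem:props}(2) gives
\[
\eps\,\Omega_{g,n+1}(\alpha,\beta)=\big(\psi_{n+1}\pi^*\Lambda^y_{g,n}-\Lambda^y_{g,n+1}\big)\prod_j\la{\alpha_j}(\psi_j)=O(\eps^2).
\]
In the remaining case $(g,n)=(0,2)$ we have $\Lambda^y_{0,3}\cdot\la\beta(0)=(-\eps^2)(-1/\eps)=\eps$.
\end{proof}

\section{The classes $\Up^{r,s}$}\label{sec:classes}

In this section we deform the model curve of an admissible type $(r,s)$, and construct its CohFT as a limit.

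\subsection{Deformation of the model curve}
Write $r=ms+\ell$ with $m\ge0$, where $\ell=1$ if $r\equiv1\pmod s$ and $\ell=s-1$ otherwise. Let $A(z)$ and $C(z)$ be monic polynomials of degrees $\ell$ and $s-\ell$. Note that \emph{one of $A$ and $C$ is linear}. Put $P=AC$ and $G(Y)=\prod_{j=1}^m(Y-q_j)$, and consider the curve
\begin{equation}\label{eq:family}
x=\frac1r\,A\,G(P),\qquad y=\frac{C}{G(P)}=\frac{P}{rx},\qquad B=\frac{dz\,dz'}{(z-z')^2}.
\end{equation}
Its parameter $t\in\C^{s+m}$ consists of the roots of $A$, the roots of $C$, and the $q_j$. At $t=0$ it is the model curve. For $\ell=1$, curves of this shape are familiar from weighted Hurwitz numbers \cite{ACEH}. Let $U$ be the Zariski open set of $t$ for which both $x$ and $x'$ have only simple roots.

\begin{lemma}\label{lem:family}
\begin{enumerate}
\item If $x'(p)=0$ and $G(P(p))\ne0$, then $y$ is regular at $p$ and $y'(p)\ne0$. In particular, the curve is simple for $t\in U$.
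\item The set $U$ is not empty.
\item The set $S$ of $t$ for which $x$ has a root of multiplicity at least three has codimension at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $y'(p)=0$, then $P'=r(xy)'$ vanishes at $p$. At this point we then have $rx'=A'G(P)$ and $y'=C'/G(P)$. So $A'(p)=C'(p)=0$, which is impossible because one of $A$ and $C$ is linear.

(2) The roots of $x$ are simple if those of $P$ are simple and the $q_j$ are distinct nonzero regular values of $P$. It remains to find one $t$ for which $x'$ has simple roots. For $A=z^\ell$ and $C=z^{s-\ell}$ we have $x'=z^{\ell-1}\widetilde G(z^s)$, where $\widetilde G=(\ell G+sYG')/r$. Every monic $\widetilde G$ of degree $m$ arises in this way. Choose one with distinct nonzero roots; then $G(0)\ne0$. This settles the case $\ell=1$. For $\ell>1$, replace $A$ by $z^\ell-\eps^{\ell-1}z$. As $\eps\to0$ we have $r\eps^{1-\ell}x'(\eps v)\to G(0)(\ell v^{\ell-1}-1)$. So the root of $x'$ at zero splits into $\ell-1$ simple roots, while the other roots stay simple.

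(3) Put $q_0=0$. The multiplicity of a root $p$ of $x$ is at most $k_1k_2$, where $k_1$ is the number of indices $0\le j\le m$ with $q_j=P(p)$, and $k_2$ is the order of $P-P(p)$ at $p$. If $k_1k_2\ge3$, then one of the following holds:
\begin{itemize}
\item three of the $q_j$ coincide;
\item two of the $q_j$ are equal to the same critical value of $P$;
\item some $q_j$ is the value of $P$ at a multiple root of $P'$.
\end{itemize}
Since $P$ is an arbitrary monic polynomial and $q_1,\dots,q_m$ are independent of it, each condition has codimension at least two.
\end{proof}

\subsection{The statement}
For $t\in U$ let $\Omega^t$ denote the classes \eqref{eq:Omega} of the curve \eqref{eq:family}. For $a\in\{1,\dots,r-1\}^n$ put
\[
D_{g,n}(a)=3g-3+n+\frac{a_1+\dots+a_n-s(2g-2+n)}r.
\]

\begin{theorem}\label{thm:classes}
Let $(r,s)$ be admissible.
\begin{enumerate}
\item The class $\Omega^t_{g,n}(z^{a_1-1}dz,\dots,z^{a_n-1}dz)$ vanishes in degrees greater than $D_{g,n}(a)$. Its part of degree $D_{g,n}(a)$ is a rational tautological class that does not depend on $t\in U$. We denote this part by $\Up^{r,s}_{g,n}(e_{a_1},\dots,e_{a_n})$; it is zero if $D_{g,n}(a)$ is not an integer.
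\item The classes $\Up^{r,s}$ form a CohFT on $(V_r,\eta)$.
\item With the convention $e_{r+1}=\zeta e_1$, we have
\[
\Up^{r,s}_{g,n+1}(v_1,\dots,v_n,e_s)=\psi_{n+1}\,\pi^*\Up^{r,s}_{g,n}(v_1,\dots,v_n).
\]
\item The Bouchard--Eynard correlators of the model curve are
\[
\om^{r,s}_{g,n}=\sum_{a_j,k_j}\int_{\Mb_{g,n}}\Up^{r,s}_{g,n}(e_{a_1},\dots,e_{a_n})
\prod_{j=1}^n\psi_j^{k_j}\,\frac{(rk_j+a_j)!^{(r)}\,dz_j}{z_j^{rk_j+a_j+1}}.
\]
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:classes}}

\subsubsection{Polynomiality}
Put $\beta_j=dP/(P-q_j)$ for $1\le j\le m$.

\begin{proposition}\label{prop:poly}
For polynomial forms $\alpha_1,\dots,\alpha_n$, $n\ge1$, the classes $\Omega^t_{g,n}(\alpha)$ and $\Omega^t_{g,n+1}(\alpha,\beta_j)$ are polynomial in $t$.
\end{proposition}

\begin{proof}
Take $t_0\notin S$ and a line through $t_0$ that meets $U$. Along this line, small discs around the critical points of $x_{t_0}$ form a degeneration. By Lemmas~\ref{lem:hartogs} and~\ref{lem:local}(1), it suffices to show that each disc is regular and that all the $\beta_i$ are harmless on it. Let $p$ be the centre of a disc.

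If $G(P(p))\ne0$, then the $\beta_i$ are holomorphic, and Proposition~\ref{prop:A} applies by Lemma~\ref{lem:family}(1).

Otherwise $P(p)=q_j$ for some $j\ge1$. Since $t_0\notin S$, the point $p$ is a root of $x$ of multiplicity exactly two. Write $rx=(P-q_j)H$, where $H=A\prod_{i\ne j}(P-q_i)$. Then
\[
y=\frac1H+\frac{q_j}{rx},\qquad \beta_j=\frac{dx}x-\frac{dH}H.
\]
For $t\in U$ the critical values of $x$ are nonzero. So by Lemma~\ref{lem:props}(1) we may replace $y$ by $1/H$, and $\beta_j$ by $-dH/H$. There are two cases.

\emph{Case $H(p)=0$.} This zero of $H$ is simple. In a Morse coordinate $u$ for $x_t$, the function $1/H$ has the form required in Proposition~\ref{prop:B}. Each of the forms $dH/H$ and $\beta_i$, $i\ne j$, is either holomorphic or the sum of $du/(u-\eps)$ and a holomorphic form. So all of them are harmless.

\emph{Case $H(p)\ne0$.} Now $1/H$, $dH/H$ and the $\beta_i$ with $i\ne j$ are holomorphic. Moreover $A(p)\ne0$, and $P'(p)=0$ because $p$ is a double root of $P-q_j$. If $H'(p)=0$, then $A'(p)=0$, and $P'=A'C+AC'$ gives $C'(p)=0$. This is impossible, so Proposition~\ref{prop:A} applies.
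\end{proof}

In particular, the value $\Omega^0$ at $t=0$ is defined on polynomial forms.

\subsubsection{Degree}
Give weight $1$ to $z$ and to the roots of $A$ and $C$, and weight $s$ to the $q_j$. Then $x$, $y$ and the Morse coordinates have weights $r$, $s-r$ and $r/2$. So the coefficients
\[
[\zeta^k]\la{z^{a-1}dz},\qquad[\zeta^k]\la{dy},\qquad[\zeta^k\zeta'^{k'}]E
\]
have weights $a-r/2-rk$, $\;s-3r/2-rk$ and $-r(k+k'+1)$, respectively. Hence the degree $D$ part of $\Omega^t_{g,n}(z^{a_1-1}dz,\dots,z^{a_n-1}dz)$ is homogeneous in $t$ of weight
\[
\sum_j\Big(a_j-\frac r2\Big)-(2g-2+n)\Big(s-\frac{3r}2\Big)-rD=r\big(D_{g,n}(a)-D\big).
\]
It is a polynomial in variables of positive weight. So it is zero if $D>D_{g,n}(a)$, it is constant if $D=D_{g,n}(a)$, and it vanishes at $t=0$ if $D<D_{g,n}(a)$. At a rational point $t\in U$ the sum \eqref{eq:Omega} has rational coefficients, being symmetric in the critical points. This proves (1).

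The identities of Lemma~\ref{lem:props}(1) with $\varphi=z^j$, $j\ge0$, persist at $t=0$, where they become the rules \eqref{eq:laplace} for $x=z^r/r$. Therefore, for polynomial forms,
\begin{equation}\label{eq:limit}
\Omega^0_{g,n}(\alpha_1,\dots,\alpha_n)=\Up^{r,s}_{g,n}(\la{\alpha_1},\dots,\la{\alpha_n}),
\end{equation}
where the Laplace transform is that of the model curve.

\subsubsection{Gluing and forgetting}
Identify $e_a\in V_r$ with $z^{a-1}dz$. Then
\[
\eta_t^{-1}=\frac{x'(z)-x'(w)}{z-w}\,dz\,dw
\]
is an element of $V_r\otimes V_r$. It is polynomial in $t$, and $\eta_0^{-1}=\sum_ae_a\otimes e_{r-a}=\eta^{-1}$.

For $t\in U$ let $\Psi(\zeta)\colon V_r\to\C^{r-1}[[\zeta]]$ be the Laplace transform at the critical points. Lemma~\ref{lem:bezout} at $\zeta=\zeta'=0$ shows that $\Psi(0)$ is an isomorphism that takes $\eta_t^{-1}$ to the standard bivector. The full lemma then says that $E=E_R$ for $R^{-1}=\Psi(\zeta)\Psi(0)^{-1}$. So the restriction of $\Omega^t$ to $V_r$ is the CohFT $R.\Lambda^y$, transported by $\Psi(0)$. Its gluing axioms, written with $\eta_t^{-1}$, are polynomial identities in $t$. At $t=0$ they give (2).

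Next, we have
\[
y\,dx=\frac{P\,dx}{rx}=\frac1r\Big(C\,dA+m\,dP+\sum_{j=1}^mq_j\beta_j\Big).
\]
Substitute this in Lemma~\ref{lem:props}(2) and let $t\to0$. The terms $q_j\Omega^t_{g,n+1}(\alpha,\beta_j)$ tend to zero by Proposition~\ref{prop:poly}, and $(C\,dA+m\,dP)/r$ tends to $z^{s-1}dz$. Together with \eqref{eq:limit}, this proves (3).

\subsubsection{The limit of the correlators}
For $t\in U$, the correlator $\om^t_{g,n}$ of \eqref{eq:family} is rational. Its only poles are at the critical points, and their order is bounded by some $M=M(g,n)$. So $\om^t_{g,n}\prod_jx'(z_j)^M/dz_j$ is a polynomial in the $z_j$ of bounded degree. By Theorem~\ref{thm:DOSS}, the expansion at infinity is
\[
\om^t_{g,n}=\sum_{i_1,\dots,i_n\ge1}\int_{\Mb_{g,n}}\Omega^t_{g,n}\big(d(z^{i_1}),\dots,d(z^{i_n})\big)\prod_j\frac{dz_j}{z_j^{i_j+1}}.
\]
Hence the coefficients of that polynomial are polynomial in $t$. It follows that $\om^t_{g,n}$ has a limit $\om^0_{g,n}$ as $t\to0$, locally uniformly on $(\C^*)^n$. By \eqref{eq:limit}, the limit is the right-hand side of (4). It is symmetric and satisfies \eqref{eq:proj}. By Theorem~\ref{thm:loop}, it remains to check \eqref{eq:loop}.

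\subsubsection{Loop equations}
As in \cite{BE,BBCKS}, we work with the whole fibre of $x$. Fix $(g,n)$ with $2g-1+n>0$, points $w_j\ne0$, and a radius $\rho>0$ smaller than all $|w_j|^r/r$. Let $t\in U$ be small, so that the disc $|X|\le\rho$ contains the critical values of $x$ and none of the $x(w_j)$. Put $\theta=dx/(rx)$, so that $\om_{0,1}=-P\theta$, and define
\[
F_t(X,Y)=\sum_{k=1}^rY^{r-k}\,\theta^{-k}\sum_{Z\subset x^{-1}(X),\ |Z|=k}\mathcal E^{(k)}_{g,n}(Z;w).
\]
Equivalently, $F_t=\theta^{-r}\mathcal E^{(r)}_{g,n}(x^{-1}(X);w)$, where $\om_{0,1}$ is replaced by $(Y-P)\theta$. This function is rational in $X$ and polynomial in $Y$. In the disc, it can have poles only at the critical values and at $X=0$.

\emph{There is no pole at a critical value.} Such a value is nonzero, so $\theta/dx$ is regular and nonzero there. Let $z,\bar z$ be two points of the fibre that collide, and regard the other points as independent variables. Group the terms of $\mathcal E^{(r)}$ by their factors that contain neither $z$ nor $\bar z$. Each group is the product of these factors with some $\mathcal E^{(2)}_{g',n'}(z,\bar z;\dots)$, and the latter is $O(dx^2)$. Indeed, for $2g'-1+n'>0$ this follows from \eqref{eq:loop} for the type $(2,3)$, where the equation with $k=1$ takes care of the added term $Y\theta$. For $(g',n')=(0,0)$ or $(0,1)$, it is an invariant quadratic differential that vanishes at the critical point, so it vanishes there to second order.

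If several pairs collide over the same value, let each pair lie over its own variable $X_i$. We obtain a meromorphic function whose only possible polar divisors are those where one $X_i$ is critical, and the argument above excludes each of them.

\emph{Behaviour at $X=0$.} The $r$ points $z_i(X)$ of the fibre are distinct and unramified at $X=0$. After division by $\theta$, a factor $\om_{0,1}$ becomes $Y-P(z_i(0))+O(X)$. Any other factor is regular, so after division by $\theta^{|Z_c|}$ it is $O(X^{|Z_c|})$. Every term has at least one factor of the second kind. Among the numbers $P(z_i(0))$, the value $0$ occurs $\ell$ times and each $q_j$ occurs $s$ times. Therefore $F_t$ is regular at $X=0$, vanishes there, and lies in the product of ideals
\[
(X,Y)^\ell\,\prod_{j=1}^m(X,Y-q_j)^s.
\]
The numbers $0,q_1,\dots,q_m$ are distinct for $t\in U$. So for $1\le b<s$ the coefficient of $X^b$ in $F_t$ is divisible by $Y^{\max(\ell-b,0)}G(Y)^{s-b}$.

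\emph{The limit.} As $t\to0$, the functions $F_t$ converge uniformly on $|X|=\rho$ to the function $F_0$ built in the same way from the $\om^0_{g,n}$, with $\theta=dz/z$. Hence $F_0$ is a power series in $X$ without constant term. For $1\le b<s$, its coefficient of $X^b$ is divisible by $Y^{\max(\ell-b,0)+m(s-b)}$.

Equation \eqref{eq:loop} says that $rb>s(k-1)$ for every monomial $X^bY^{r-k}$ of $F_0$. This is clear for $b\ge s$. For $1\le b<s$ the divisibility gives $k\le mb+\min(\ell,b)$, and so
\[
rb-s(k-1)\ \ge\ \ell b-s\big(\min(\ell,b)-1\big)=
\begin{cases}b,&\ell=1,\\ s-b,&\ell=s-1.\end{cases}
\]
Both values are positive. This proves (4), and completes the proof of Theorem~\ref{thm:classes}.\qed

\begin{remark}
As an example, let $a_1+a_2+a_3=s$. Then $\Up^{r,s}_{0,3}(e_{a_1},e_{a_2},e_{a_3})$ is the sum of $z^{s-3}/(y'x'')$ over the critical points. At these points $1/y'=-A^2G'(P)$ if $A$ is linear, and $1/y'=G(P)+PG'(P)$ if $C$ is linear. The residue at infinity gives the values $-m$ and $m+1$, respectively. For instance, $\Up^{5,3}_{0,3}(e_1,e_1,e_1)=2$. For $r=2$ the construction gives $\Up^{2,3}=1$ and $\Up^{2,1}=\Theta$.
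\end{remark}

\begin{remark}
The vanishing in Theorem~\ref{thm:classes}(1) is a family of tautological relations. Its proof uses only Pixton's relations and the vanishing of the classes $K_D$. Both hold in the Chow ring, by \cite{Jan17} and \cite[Theorem C]{GJ}, so the relations of part (1) hold there too.
\end{remark}

\section{Identification of the two theories}\label{sec:id}

In this section we let the Givental group act on the classes $\Up^{r,s}$ and identify the result with the recursion on admissible local curves.

\subsection{Local curves}
Fix admissible pairs $(r_i,s_i)$ and numbers $h_i\ne0$, $1\le i\le N$. Let $\Up$ be the CohFT on $V=\bigoplus_iV_{r_i}$ given by $\Up_{g,n}=\bigoplus_ih_i^{2-2g-n}\Up^{r_i,s_i}_{g,n}$. We call $T\in V[[\zeta]]$ \emph{admissible} if it contains only monomials $\zeta^ke_{(i,a)}$ with $r_ik+a>s_i$. Such a series may have constant and linear terms, so the translation needs a justification.

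\begin{lemma}\label{lem:T}
For admissible $T$, the sum \eqref{eq:transl} for $T\Up$ is finite and defines a CohFT. Formula \eqref{eq:transl} remains true for $v_j\in V[[\zeta]]$.
\end{lemma}

\begin{proof}
We may assume that $N=1$. Call $rk+a$ the index of $\zeta^ke_a$. By Theorem~\ref{thm:classes}(1), $\Up_{g,n}$ vanishes for dimension reasons on monomials of total index greater than $s(2g-2+n)$. Each insertion of $T$ raises the total index by at least $s+1$, and raises this bound by $s$. So the sum is finite. The same count gives
\begin{equation}\label{eq:tails}
\Up_{0,m+2}(v,v',T,\dots,T)=0,\qquad\Up_{0,m+1}(v,T,\dots,T)=0.
\end{equation}
The gluing axioms follow from those of $\Up$ by base change, that is, by distributing the forgotten points over the components. Finally, $\psi_j-\pi_m^*\psi_j$ is the sum of the divisors on which the $j$-th point and some of the forgotten points form a rational tail. By the gluing axiom and \eqref{eq:tails}, the class $\Up_{g,n+m}(v_1,\dots,v_n,T,\dots,T)$ restricts to zero on these divisors. The last claim follows from the projection formula.
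\end{proof}

Define an operator on one-forms by $\mathcal D\alpha=-d(\alpha/dx)$, and put $W^\mu_k=\mathcal D^k\,d\xi^\mu_0$.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item Let $R$ be a symplectic series on $V$, and let $T$ be admissible. Define an admissible local curve by
\[
x^i=\frac{z^{r_i}}{r_i},\qquad y^idx^i=h_iz^{s_i-1}dz-\tau^i,\qquad\la\tau=T,\qquad\la{B_\reg}=E_R,
\]
where $\tau$ and $B_\reg$ contain no forms $z^{r_ik-1}dz$. Then its Bouchard--Eynard correlators are the descendant integrals of the CohFT $R.T\Up$:
\begin{equation}\label{eq:main}
\om_{g,n}=\sum_{\mu_j,k_j}\int_{\Mb_{g,n}}(R.T\Up)_{g,n}(e_{\mu_1},\dots,e_{\mu_n})\prod_{j=1}^n\psi_j^{k_j}\,W^{\mu_j}_{k_j}(z_j).
\end{equation}
\item Conversely, take any admissible local curve, and define $T$ and $E$ by \eqref{eq:dict}. Then $T$ is admissible, and the correlators are given by \eqref{eq:expansion} with the tautological classes $\Lambda=E\star T\Up$.
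\end{enumerate}
\end{theorem}

\begin{proof}
We start with (2). The series $T$ is admissible because $\tau^i=O(z^{s_i})\,dz$. By Theorem~\ref{thm:classes}(4), a vertex in Theorem~\ref{thm:decomp} contributes the integral of $\Up$ evaluated on the Laplace transforms of its arguments. By \eqref{eq:tails}, a graph contributes zero unless it remains stable when its dilaton leaves are removed. By Lemma~\ref{lem:T}, the sum over the dilaton leaves replaces $\Up$ by $T\Up$ at each vertex. Thus $\om_{g,n}[\alpha]=\int(E\star T\Up)_{g,n}(\la{\alpha_1},\dots,\la{\alpha_n})$, which is (2).

Now suppose that $E=E_R$. Define forms $\widetilde W^\mu_k$ by
\[
\sum_{\mu,k}\zeta^ke_\mu\,\widetilde W^\mu_k=R(\zeta)\sum_{\mu,k}\zeta^ke_\mu\,d\xi^\mu_k.
\]
Then $\widetilde W^\mu_0=d\xi^\mu_0$, and (2) is formula \eqref{eq:main} with $\widetilde W$ in place of $W$. It remains to compare these forms.

By \eqref{eq:laplace} we have $\la{\mathcal D\alpha}=-\zeta^{-1}\la\alpha$. For $\mu=(i,a)$, the polar part of $d\xi^\mu_k$ is
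\[
(r_ik+a)!^{(r_i)}z^{-r_ik-a-1}dz=\mathcal D^{k+1}(z^{r_i-a-1}dz),
\]
and its transform is $(-\zeta)^{-k-1}e^\mu$. The regular parts of the $d\xi^\mu_k$ are the coefficients of $B_\reg$. Hence, on any admissible local curve,
\begin{equation}\label{eq:xi}
\sum_{\mu,k}\zeta^ke_\mu\otimes\la{d\xi^\mu_k}(\zeta')=E(\zeta,\zeta')-\frac{\eta^{-1}}{\zeta+\zeta'},
\end{equation}
where the fraction is expanded in powers of $\zeta$. For $E=E_R$, apply $R(\zeta)$ to the first factor. This gives $\la{\widetilde W^\mu_k}=(-\zeta)^{-k-1}R^{-1}(\zeta)e^\mu$, and therefore
\begin{equation}\label{eq:WW}
\la{\widetilde W^\mu_k}=(-\zeta)^{-k}\la{d\xi^\mu_0}=\la{W^\mu_k}.
\end{equation}
On the curve in (1), neither $W^\mu_k$ nor $\widetilde W^\mu_k$ contains a form $z^{r_ij-1}dz$, $j\in\mathbb Z$. The Laplace transform is injective on such forms, so $\widetilde W^\mu_k=W^\mu_k$.
\end{proof}

\begin{remark}
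If all types are $(2,3)$, then $\Up$ is a sum of rescaled trivial theories, and part (1) gives \cite[Theorem 4.1]{DOSS} in our normalization. The congruence condition cannot be dropped. For the other coprime pairs with $1\le s\le r+1$, the recursion produces non-symmetric differentials \cite{BBCCN}, whereas the right-hand side of \eqref{eq:main} is symmetric for any CohFT.
\end{remark}

\subsection{Compact curves}
On a compact curve the series $E$ always has the form $E_R$. Factorizations of this kind are due to Eynard \cite{Eyn} and to Borot, Kramer and Sch\"uler \cite{BKS}. We include a short argument in our notation.

\begin{corollary}\label{cor:compact}
Let $dx$ be a meromorphic differential on a compact Riemann surface, and let $B$ be the fundamental bidifferential normalized on a choice of $A$-cycles. Suppose that germs of $y$ are given at all zeros of $dx$, and that the resulting local curve is admissible. Then there is a symplectic series $R$ for which \eqref{eq:main} holds. In particular, the correlators are the descendant integrals of a tautological CohFT.
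\end{corollary}

\begin{proof}
Let $L$ be the span of the $d\xi^\mu_k$. It consists of the meromorphic forms with zero $A$-periods whose poles are at the zeros of $dx$ and whose polar parts contain no forms $z^{r_ij-1}dz$. This description shows that $\mathcal DL\subset L$. The Laplace transform is injective on $L$, since $\la{d\xi^\mu_k}$ has the polar part $(-\zeta)^{-k-1}e^\mu$.

Define $R$ by $R^{-1}(\zeta)e^\mu=-\zeta\la{d\xi^\mu_0}$, and put $Q=\eta^{-1}-(\zeta+\zeta')E$. By \eqref{eq:xi}, the coefficient of $\zeta^ke_\mu$ in $-Q/\zeta'$ is $\la{d\xi^\mu_k-\mathcal D\,d\xi^\mu_{k-1}}(\zeta')$, where $d\xi^\mu_{-1}=0$. It belongs to $\la L$ and has at most a simple pole, so it is a linear combination of the $\la{d\xi^\nu_0}$. Hence
\[
Q=\sum_\nu v_\nu(\zeta)\otimes R^{-1}(\zeta')e^\nu
\]
for some series $v_\nu$ with $v_\nu(0)=e_\nu$. Since $Q$ is symmetric, a comparison of $Q(\zeta,0)$ with $Q(0,\zeta)$ gives $v_\nu=R^{-1}(\zeta)e_\nu$. Thus $R$ is symplectic and $E=E_R$. Both $W^\mu_k$ and $\widetilde W^\mu_k$ lie in $L$, so they are equal by \eqref{eq:WW}. This proves \eqref{eq:main}.
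\end{proof}

\end{document}
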